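\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{theorem}{\sc Theorem}
\newtheorem{proposition}{\sc Proposition}
\newtheorem{lemma}{\sc Lemma}
\newtheorem{corollary}{\sc Corollary}
\newtheorem{fact}{\sc Fact}
\theoremstyle{definition}
\newtheorem{definition}{\sc Definition}
\newtheorem{remark}{\sc Remark}
\newtheorem{example}{\sc Example}

\def\RR{\mathbb R}
\def\EE{\mathbb E}
\def\H{\mathcal H}
\def\I{\mathcal I}
\def\B{\mathcal B}
\def\C{\mathcal C}
\def\X{\mathcal X}
\def\A{\mathcal A}
\def\Id{\mathrm{Id}}
\def\eps{\varepsilon}
\def\<{\langle}
\def\>{\rangle}
\def\leq{\leqslant}
\def\geq{\geqslant}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\mmse}{mmse}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\prox}{prox}

\title[Proximity operators and nearly linear models]{Proximity operators and a characterization of\\ nearly linear models}
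\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the signal models that are close to a linear subspace, in the presence of Gaussian noise and with constants independent of the dimension. Suppose that the sum of two independent samples of a prior carries $\delta$ more nats through the noise than a single sample. We prove that there is a subspace of dimension at most $8\delta$ modulo which the prior carries at most $11\delta$ nats. The proof studies a proximity operator with convex penalty that optimal transport attaches to every prior.

When the noise vanishes, this gives a short analytic proof of the weak polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao. At positive noise, it extends that theorem to approximate sums in an arbitrary Hilbert space. As an application, we show that the minimax denoising risk of every compact convex set is, up to a universal factor, the least value of the dimension of a subspace plus the information capacity of the set modulo that subspace.
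\end{abstract}

\maketitle

\section{Introduction and overview}\label{sec:overview}

A proximity operator is a denoiser defined by a penalized least squares problem. Moreau \cite{Moreau} described those that come from convex penalties. Gribonval and Nikolova \cite{GN} treated arbitrary penalties, and found that proximity operators are exactly the selections of subdifferentials of convex potentials. The same maps solve quadratic optimal transport problems, and the discussion in \cite{GN} calls for a better understanding of this link.

This paper uses the link to answer a structural question. The simplest signal models are linear subspaces, which are denoised by orthogonal projections. When is a model \emph{nearly linear}, so that a projection and a search through a short list suffice to denoise it? Since a subspace is closed under addition, there is a natural test: the sum of two signals should be barely more complex than one signal. We prove that a model which passes this test is nearly linear, in every dimension and at every noise level. One motivation is to understand what determines the difficulty of denoising under a convex constraint. Another comes from additive combinatorics, where the noiseless version of the question was settled only recently.

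\subsection{Characterization of nearly linear models}

A \emph{prior} is a random vector $\theta$ in $\RR^n$ with $\EE\|\theta\|^2<\infty$. Let $\xi$ be an independent standard Gaussian vector; other noise levels are covered by rescaling $\theta$. The \emph{information} and the \emph{doubling} of $\theta$ are
\[
\I(\theta):=I(\theta;\theta+\xi),\qquad \delta(\theta):=\I(\theta+\theta')-\I(\theta),
\]
where $I$ is mutual information in nats and $\theta'$ is an independent copy of $\theta$. For a linear subspace $F$, we write $Q_F$ for the orthogonal projection onto $F^\perp$.

The doubling is small if the information is small, since $\delta(\theta)\leq\I(\theta)$. It is also small for a Gaussian prior of arbitrarily large variance on a subspace of low dimension. Our main result says that every prior with small doubling combines these two features.

\begin{theorem}\label{th:inverse}
For every prior $\theta$ in $\RR^n$ there is a linear subspace $F\subset\RR^n$ such that
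\[
\dim F\leq 8\,\delta(\theta)\qquad\text{and}\qquad \I(Q_F\theta)\leq 11\,\delta(\theta).
\]
\end{theorem}

This is deduced in Section~\ref{sec:main} from Theorem~\ref{th:main}, a statement about proximity operators. There is no assumption on the shape of the prior and no dependence on $n$ or on the signal-to-noise ratio. Both bounds are of the best possible order (Section~\ref{sec:examples}).

Letting the noise vanish gives a statement about the Shannon entropy $H$.

\begin{corollary}\label{cor:noiseless}
Let $\theta$ take finitely many values in $\RR^n$, and set $\delta_0:=H(\theta+\theta')-H(\theta)$. There is a subspace $F$ with $\dim F\leq 8\delta_0$ and $H(Q_F\theta)\leq 11\delta_0$.

In particular, if $\X\subset\RR^n$ is finite and non-empty and $|\X+\X|\leq K|\X|$, then some affine subspace of dimension at most $8\log K$ contains at least $K^{-11}|\X|$ points of $\X$.
\end{corollary}

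Up to the constants, the second assertion is known. It is the \emph{weak polynomial Freiman--Ruzsa theorem} over $\mathbb Z$. After partial results \cite{PZ}, it was reduced to Marton's conjecture in $\mathbb F_2^n$ by Green, Manners and Tao \cite{GMT}, and that conjecture was proved by Gowers, Green, Manners and Tao \cite{GGMT}. Our proof uses neither step.

The reduction in \cite{GMT} works modulo $2$ and needs exact additive relations. Rounding approximate relations to a lattice costs in general an entropy proportional to the ambient dimension, so Theorem~\ref{th:inverse} is not obtained in that way. Its geometric form is the following theorem, in which sums are only controlled up to an error $\eps$. Here $\B$ is the closed unit ball of a real Hilbert space $\H$ of any dimension.

\begin{theorem}\label{th:sets}
There is a universal constant $C$ such that the following hold for all $K\geq2$ and $\eps>0$.
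\begin{enumerate}[\rm(a)]
\item Let $\Theta\subset\H$ be bounded and non-empty, and assume that $\Theta+\Theta\subset\Theta+T+\eps\B$ with $|T|\leq K$. Then there are a subspace $F$ and a set $T'$ such that
\[
\Theta\subset F+T'+C\eps\B,\qquad \dim F\leq C\log K,\qquad |T'|\leq K^C .
\]
\item Let $\X\subset\H$ be finite and non-empty, with mutual distances larger than $120\eps$. Assume that $\X+\X$ is covered by $K|\X|$ balls of radius $\eps$. Then at least $K^{-C}|\X|$ points of $\X$ lie within distance $C\eps$ of an affine subspace of dimension at most $C\log K$.
\end{enumerate}
\end{theorem}

Part (a) has an easy converse (Remark~\ref{rem:converse}), so it characterizes the subsets of bounded approximate groups of $\H$.

Entropic sumset theory goes back to Ruzsa and Tao \cite{Tao10}, and was developed for differential entropy in \cite{KM}. The closest results we know at positive resolution are Hochman's inverse theorem \cite{Hochman}, whose parameters depend on the dimension, and stability estimates for the entropy power inequality under log-concavity \cite{CFP,EM}.

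\subsection{The proximity operator attached to a prior}

The proximity operator of a proper convex lower semicontinuous (l.s.c.) penalty $\varphi$ is $\prox_\varphi(y):=\arg\min_x\{\frac12\|y-x\|^2+\varphi(x)\}$. We use the following characterization.

\begin{proposition}[{\cite[Corollary 10.c]{Moreau}, see also \cite[Proposition 1]{GN}}]\label{prop:moreau}
A map $f:\RR^n\to\RR^n$ equals $\prox_\varphi$ for some proper convex l.s.c. $\varphi$ if and only if it is the gradient of a convex function and is $1$-Lipschitz.
\end{proposition}

The conditional mean $\EE[\theta\,|\,\theta+\xi]$ is a proximity operator \cite{Gribonval}, but in general its penalty is not convex. We replace it by the denoiser whose \emph{residual} has exactly the law of the noise.

\begin{definition}\label{def:denoiser}
Let $S_\theta$ be the Brenier map that sends the law of $\theta+\xi$ to the law of $\xi$. The \emph{transport denoiser} of $\theta$ is $f_\theta:=\Id-S_\theta$.
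\end{definition}

We show that $f_\theta$ always has a convex penalty, and that
\begin{equation}\label{eq:risk}
\EE\|f_\theta(\theta+\xi)-\theta\|^2\leq 8\,\delta(\theta).
\end{equation}
The subspace of Theorem~\ref{th:inverse} is an eigenspace of the mean Jacobian of such a denoiser, after a suitable linear change of the prior. Optimal transport has been used for denoising before \cite{GS,Liang}, with the different aim of reproducing the law of the signal.

\subsection{The case of convex models}

The minimax risk of a set $\C\subset\RR^n$ is
\[
R(\C):=\inf_{g}\ \sup_{x\in\C}\ \EE\|g(x+\xi)-x\|^2,
\]
where $g$ ranges over all measurable maps. The \emph{capacity} $\capa(\C)$ is the supremum of $\I(\theta)$ over priors taking finitely many values in $\C$. It is a global measure of size, which gives the order of $R(\C)$ for many large classes \cite{YB} but not, for instance, for a long segment. For convex sets, a subspace accounts for the whole discrepancy.

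\begin{theorem}\label{th:convex}
For every non-empty compact convex set $\C\subset\RR^n$,
\[
R(\C)\ \leq\ \inf_{F}\big\{\dim F+2\capa(Q_F\C)\big\}\ \leq\ 51\,R(\C),
\]
where the infimum is over linear subspaces of $\RR^n$.
\end{theorem}

Neykov \cite{Neykov} expressed the order of $R(\C)$ through local packing numbers. The formula above has consequences that are not apparent from that description. For example, the minimax risk is subadditive under Minkowski sums of convex sets, up to a universal factor.

\subsection{Organization of the paper}

Section~\ref{sec:main} states the main theorem on transport denoisers, derives Theorem~\ref{th:inverse}, Corollary~\ref{cor:noiseless} and Theorem~\ref{th:sets}(a), and gives examples. Section~\ref{sec:convex} treats convex models. The remaining proofs are in the Appendix.

\subsection{Discussion}

The subspace $F$ comes from Brouwer's fixed point theorem, and we have no efficient way to compute it. The theorems also say nothing about the arithmetic structure of the prior along $F$. In particular, they do not settle the strong form of the polynomial Freiman--Ruzsa conjecture over $\mathbb Z$.

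Gaussian noise enters through Caffarelli's contraction theorem, which makes the penalty of $f_\theta$ convex. It would be interesting to know whether the Bregman proximity operators characterized in \cite{GN} can play the same role for other noise models.

\section{Main results}\label{sec:main}

\subsection{Detailed notations}

The noise $\xi$ is independent of all other random variables, and $\gamma$ denotes its density. With $h$ the differential entropy, $\I(\theta)=h(\theta+\xi)-h(\xi)$. We set $\mmse(\theta):=\EE\|\theta-\EE[\theta\,|\,\theta+\xi]\|^2$. For symmetric matrices, $M\preceq N$ means that $N-M$ is positive semi-definite.

If $\theta$ takes finitely many values in a Hilbert space $\H$, then $\I(\theta)$ and $\mmse(\theta)$ are computed in any finite-dimensional subspace containing these values. The choice does not matter. This defines $\capa(\Theta)$ for $\Theta\subset\H$. It is finite when $\Theta$ is bounded, because $\I(\theta)\leq\frac12\EE\|\theta\|^2$.

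The next two lemmas collect standard estimates. They are proved in Appendix~\ref{app:lemmas}.

\begin{lemma}\label{lem:info}
Let $\theta,\eta$ be priors, not necessarily independent.
\begin{enumerate}[\rm(a)]
\item If they are independent and $A$ is linear with norm at most $1$, then
\[
0\leq\I(A\theta+A\eta)-\I(A\theta)\leq\I(\theta+\eta)-\I(\theta).
\]
In particular $\I(A\theta)\leq\I(\theta)$ and $\delta(A\theta)\leq\delta(\theta)$.
\item $\I(2\theta)-\I(\theta)\leq\frac32\mmse(\theta)$, and $\mmse(\theta)\leq\dim F+2\,\I(Q_F\theta)$ for every subspace $F$.
\item $\I(\theta+\eta)\leq2\,\I(\theta)+2\,\I(\eta)$.
\item If $\|\eta\|\leq\eps$ almost surely, then $\I(\theta+\eta)\leq\I(\theta)+\eps\sqrt{\mmse(\theta)}+\eps^2/2$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:cover}
If $\Gamma\subset\H$ and $\capa(\Gamma)\leq c$, then $\Gamma$ is covered by at most $4e^c$ balls of radius $\sqrt{8(c+\log5)}$ centered in $\Gamma$.
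\end{lemma}

\subsection{Main theorem}

The maps $S_\theta$ and $f_\theta$ are Lipschitz (Appendix~\ref{app:reminders}), so we can define the \emph{mean Jacobian}
\[
J(\theta):=\EE\,Df_\theta(\theta+\xi).
\]
Its trace is the number of degrees of freedom of the denoiser.

\begin{theorem}\label{th:main}
Let $\theta$ be a prior in $\RR^n$.
\begin{enumerate}[\rm(a)]
\item The map $f_\theta$ is the proximity operator of a proper convex l.s.c. penalty. The matrix $J(\theta)$ is symmetric, $0\preceq J(\theta)\preceq\Id$, and
\[
\EE\|f_\theta(\theta+\xi)-\theta\|^2=2\tr J(\theta).
\]
\item $\tr J(\theta)\leq4\,\delta(\theta)$.
\item If $J(\theta)\preceq\frac12\Id$, then $\I(\theta)\leq2\,\delta(\theta)+3\log2\cdot\tr J(\theta)$.
\item There are a symmetric matrix $A$ with $0\preceq A\preceq\Id$ and a subspace $F$ such that
\[
J(A\theta)\preceq\tfrac12\Id,\qquad J(A\theta)v=\tfrac12v\quad\forall v\in F,\qquad Av=v\quad\forall v\in F^\perp .
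\]
\end{enumerate}
\end{theorem}

The proof is given in Appendix~\ref{app:main}. Parts (a) and (b) imply \eqref{eq:risk}. Part (c) says that the information can be much larger than the doubling only if the denoiser lets some fixed direction pass. Part (d) attenuates the signal in such directions and leaves the others untouched.

\begin{proof}[Proof of Theorem~\ref{th:inverse}]
Take $A$ and $F$ from (d). By (a), (b) and Lemma~\ref{lem:info}(a),
\[
\tfrac12\dim F\leq\tr J(A\theta)\leq4\,\delta(A\theta)\leq4\,\delta(\theta).
\]
Since $A$ is symmetric and fixes $F^\perp$ pointwise, $Q_FA=Q_F$. Applying (c) to the prior $A\theta$ gives
\[
\I(Q_F\theta)=\I(Q_FA\theta)\leq\I(A\theta)\leq(2+12\log2)\,\delta(\theta)\leq11\,\delta(\theta).\qedhere
\]
\end{proof}

\subsection{Specialization to the noiseless case}

\begin{proof}[Proof of Corollary~\ref{cor:noiseless}]
For each $s>0$, data processing gives
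\[
\delta(s\theta)=I(\theta';s\theta+s\theta'+\xi)\leq I(\theta';\theta+\theta')=\delta_0 .
\]
Theorem~\ref{th:inverse} provides $F_s$ with $\dim F_s\leq8\delta_0$ and $\I(sQ_{F_s}\theta)\leq11\delta_0$. Choose $s_j\to\infty$ such that $Q_{F_{s_j}}$ converges. The limit is $Q_F$ for a subspace with $\dim F\leq8\delta_0$.

Fix $s$. By Lemma~\ref{lem:info}(a), $\I(sQ_{F_{s_j}}\theta)\leq11\delta_0$ as soon as $s_j\geq s$. The information depends continuously on the positions of the atoms, so $\I(sQ_F\theta)\leq11\delta_0$. As $s\to\infty$, the left-hand side tends to $H(Q_F\theta)$.

If $\theta$ is uniform on $\X$, then $\delta_0\leq\log K$. Some value of $Q_F\theta$ has probability at least $e^{-H(Q_F\theta)}\geq K^{-11}$, and its preimage under $Q_F$ is the required affine subspace.
\end{proof}

\subsection{Application to subsets of a Hilbert space}

To control every point of a set, we apply Theorem~\ref{th:inverse} to a prior that nearly achieves the capacity.

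\begin{proposition}\label{prop:capacity}
Let $\Theta\subset\H$ be bounded and non-empty, and set $\Delta:=\capa(\Theta+\Theta)-\capa(\Theta)$. There is a subspace $F$ with
\[
\dim F\leq8\Delta\qquad\text{and}\qquad\capa(Q_F\Theta)\leq13\Delta .
\]
Moreover $\mmse(\theta)\leq34\Delta$ for each prior $\theta$ taking finitely many values in $\Theta$.
\end{proposition}

\begin{proof}
All priors in this proof take finitely many values in $\Theta$. Let $\alpha>0$, and choose a prior $U$ with $\I(U)\geq\capa(\Theta)-\alpha$. For each prior $\theta$ independent of $U$,
\begin{equation}\label{eq:mask}
\I(U+\theta)-\I(U)\leq\Delta+\alpha .
\end{equation}
In particular $\delta(U)\leq\Delta+\alpha$. Theorem~\ref{th:inverse}, applied in the span of the values of $U$, gives $F$ with $\dim F\leq8(\Delta+\alpha)$ and $\I(Q_FU)\leq11(\Delta+\alpha)$. By Lemma~\ref{lem:info}(a) and \eqref{eq:mask},
\[
\I(Q_F\theta)\leq\I(Q_FU+Q_F\theta)\leq\I(Q_FU)+\Delta+\alpha\leq12(\Delta+\alpha).
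\]
Thus $\capa(Q_F\Theta)\leq12(\Delta+\alpha)$. As $\dim F$ is an integer, $\dim F\leq8\Delta$ when $\alpha$ is small enough. If $\Delta>0$, we also require $\alpha\leq\Delta/12$. If $\Delta=0$, then $F=\{0\}$ for all small $\alpha$, and we let $\alpha\to0$. The last claim follows from Lemma~\ref{lem:info}(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sets}(a)]
Set $k:=\log K$ and rescale so that $\eps^2=k$. A prior $\zeta$ taking finitely many values in $\Theta+\Theta$ can be written $\zeta=\theta+\tau+\eta$. Here $\theta\in\Theta$, $\tau\in T$ and $\eta\in\eps\B$ are functions of $\zeta$. By the chain rule,
\[
\I(\zeta)\leq H(\tau)+I(\zeta;\zeta+\xi\,|\,\tau).
\]
Conditionally on $\tau$, apply Lemma~\ref{lem:info}(d) and the last claim of Proposition~\ref{prop:capacity}. This yields
\[
\I(\zeta)\leq k+\capa(\Theta)+\sqrt{34k\Delta}+k/2 .
\]
Taking the supremum over $\zeta$ gives $\Delta\leq\frac32k+\sqrt{34k\Delta}$, hence $\Delta\leq37k$.

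Proposition~\ref{prop:capacity} now gives $\dim F\leq296k$ and $\capa(Q_F\Theta)\leq481k$. By Lemma~\ref{lem:cover}, $Q_F\Theta$ is covered by at most $4K^{481}\leq K^{483}$ balls of radius $63\eps$. Let $T'$ be the set of their centers.
\end{proof}

Part (b) follows from (a) by a combinatorial argument, given in Appendix~\ref{app:sumset}.

\begin{remark}\label{rem:converse}
Conversely, let $F$ be finite-dimensional and $T'$ finite. Each bounded subset of $F+T'+\eps\B$ lies in $\Theta:=(F\cap r\B)+T'+\eps\B$ for some $r$. The ball $F\cap2r\B$ is covered by $5^{\dim F}$ translates of $F\cap r\B$. Hence $\Theta+\Theta\subset\Theta+T+\eps\B$ with $|T|\leq5^{\dim F}|T'|$.
\end{remark}

\subsection{Illustration on examples}\label{sec:examples}

\begin{example}[Gaussian prior]
Let $\theta$ be centered Gaussian in $\RR^d$ with covariance $s^2\Id$. Then $f_\theta(y)=(1-(1+s^2)^{-1/2})\,y$, which has a quadratic penalty, and
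\[
\I(\theta)=\frac d2\log(1+s^2),\qquad\delta(\theta)=\frac d2\log\frac{1+2s^2}{1+s^2}\leq\frac d2\log2 .
\]
If $F\neq\RR^d$, then $\I(Q_F\theta)\geq\frac12\log(1+s^2)$, which is unbounded in $s$. So the constant $8$ in Theorem~\ref{th:inverse} cannot be lowered below $2/\log2\approx2.88$.
\end{example}

\begin{example}[Orthonormal dictionary]
Let $\theta$ be uniform on $N$ orthonormal vectors, so that $\delta_0\leq\log N$. At most $2\dim F$ of these vectors share their image under $Q_F$ with another one. Hence $H(Q_F\theta)=(1-o(1))\log N$ whenever $\dim F=o(N)$. So the constant $11$ cannot be lowered below $1$.
\end{example}

\begin{example}[Perturbed grid]
Take the grid $\{1,\dots,L\}^d$ and move each point by $\eps<1/240$ in its own new orthogonal direction. The resulting set $\X$ is affinely independent and has no nontrivial additive relation, so Corollary~\ref{cor:noiseless} reveals nothing about it. However, $\X+\X$ is covered by $2^d|\X|$ balls of radius $2\eps$, and Theorem~\ref{th:sets}(b) applies with $K=2^d$.
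\end{example}

\section{How hard is it to denoise a convex model?}\label{sec:convex}

A convex set satisfies $\C+\C=2\C$. Adding two of its signals is therefore no worse than halving the noise, and the effect of this is controlled by the minimax risk.

\begin{proof}[Proof of Theorem~\ref{th:convex}]
By the minimax theorem of decision theory \cite[Chapter 2]{LeCam}, $R(\C)$ is the supremum of $\mmse(\theta)$ over priors taking finitely many values in the compact set $\C$. The first inequality then follows from Lemma~\ref{lem:info}(b). The same lemma gives
\[
\Delta=\capa(2\C)-\capa(\C)\leq\tfrac32R(\C).
\]
By Proposition~\ref{prop:capacity}, there is a subspace $F$ with
\begin{equation}\label{eq:convexF}
\dim F\leq12\,R(\C),\qquad\capa(Q_F\C)\leq\tfrac{39}2R(\C).
\end{equation}
This gives the second inequality.
\end{proof}

\begin{corollary}\label{cor:calculus}
Let $\C,\C_1,\C_2\subset\RR^n$ be non-empty, compact and convex.
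\begin{enumerate}[\rm(a)]
\item $R(\C_1+\C_2)\leq90\,\big(R(\C_1)+R(\C_2)\big)$. In particular $R(\C-\C)\leq180\,R(\C)$.
\item $R(A\C)\leq51\,R(\C)$ for each linear map $A$ of norm at most $1$.
\item If $R(\C)\geq1$, there are a subspace $F$ and a finite set $T$ with $\dim F+\log|T|\leq C\,R(\C)$ such that projection onto $F+T$ has risk at most $C\,R(\C)$ on $\C$. Here $C$ is universal.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) Take $F_i$ as in \eqref{eq:convexF} for $\C_i$, and let $F:=F_1+F_2$. Since $Q_F=Q_FQ_{F_i}$, Lemma~\ref{lem:info}(a) and (c) give
\[
\capa(Q_F(\C_1+\C_2))\leq2\capa(Q_{F_1}\C_1)+2\capa(Q_{F_2}\C_2).
\]
Apply the first inequality of Theorem~\ref{th:convex}.

(b) Take $F$ as in \eqref{eq:convexF}. Since $Q_{AF}A=Q_{AF}AQ_F$, we have $\capa(Q_{AF}A\C)\leq\capa(Q_F\C)$. Apply the same inequality with the subspace $AF$.

(c) By \eqref{eq:convexF} and Lemma~\ref{lem:cover}, $Q_F\C\subset T+\rho\B$ for some $T\subset F^\perp$, with $\log|T|$ and $\rho^2$ at most a universal multiple of $R(\C)$. We conclude as in model selection \cite{BM}. Fix $x\in\C$ and $t_0\in T$ with $\|t_0-Q_Fx\|\leq\rho$. Let $\hat t$ be a point of $T$ nearest to $Q_F(x+\xi)$, and set $e:=\|\hat t-Q_Fx\|$. Let $G$ be the maximum of $0$ and of the variables $\<\xi,t-t_0\>/\|t-t_0\|$, for $t\in T\setminus\{t_0\}$. Then
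\[
e^2\leq\rho^2+2\<\xi,\hat t-t_0\>\leq\rho^2+2G(e+\rho),
\]
so $e\leq\rho+2G$. A union bound gives $\EE G^2\leq2\log|T|+2$. The risk of the projection equals $\dim F+\EE e^2$.
\end{proof}

Projection onto $F+T$ is a proximity operator in the sense of \cite{GN}, whose nonconvex penalty is the indicator function of a finite union of parallel subspaces. By (c), this very small class of penalties attains the minimax rate of every compact convex model with $R(\C)\geq1$.

\begin{example}[Convexity is needed]
Let $\Theta$ be the union of the segments $[0,se_i]$, where $e_1,\dots,e_n$ is the canonical basis and $n\geq2$. Its minimax risk is $O(\log n)$ for every $s$, by thresholding. If $F\neq\RR^n$, then $Q_F\Theta$ contains a segment of length at least $s/\sqrt n$. So for large $s$ the infimum in Theorem~\ref{th:convex} equals $n$.
\end{example}

\appendix

\section{Proofs}

\subsection{Reminders on optimal transport}\label{app:reminders}

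We use three classical results.

\begin{fact}[{\cite{Brenier,McCann95}, \cite[Theorem 4.4]{McCann97}}]\label{fact:brenier}
Let $Y$ have a density $p$ on $\RR^n$ and a finite second moment. There is a gradient $S$ of a convex function such that $S(Y)$ has density $\gamma$. It is unique $p$-almost everywhere, and $p=(\gamma\circ S)\det DS$ holds $p$-almost everywhere.
\end{fact}

\begin{fact}[{Caffarelli \cite{Caffarelli}, see \cite[Theorem 1]{CP}}]\label{fact:caffarelli}
If moreover $p=e^{-V}$, where $V$ is smooth on $\RR^n$ and $\nabla^2V\preceq\Id$, then $S$ is $1$-Lipschitz.
\end{fact}

\begin{fact}\label{fact:area}
Let $W$ have a positive density $r$ on $\RR^m$, let $q$ be a probability density, and let $\Psi:\RR^m\to\RR^m$ be Lipschitz and injective. Then
\[
\EE\log\frac{q(\Psi(W))\,|\det D\Psi(W)|}{r(W)}\leq0 .
\]
\end{fact}

Fact~\ref{fact:area} is Jensen's inequality combined with the area formula \cite[Chapter 3]{EG}, which gives $\int(q\circ\Psi)|\det D\Psi|\leq1$.

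Let $\theta$ be a prior and let $p=e^{-V}$ be the density of $Y:=\theta+\xi$. Direct differentiation gives
\begin{equation}\label{eq:tweedie}
\nabla V(y)=y-\EE[\theta\,|\,Y=y],\qquad\nabla^2V(y)=\Id-\operatorname{Cov}(\theta\,|\,Y=y)\preceq\Id .
\end{equation}
Hence $S:=S_\theta$ is $1$-Lipschitz. (Caffarelli's theorem is applied to Gaussian convolutions in \cite{Valdimarsson}.) The matrix $M:=DS(Y)$ is almost surely symmetric, with $0\prec M\preceq\Id$. We record three consequences.

First, $\log p(Y)=\log\gamma(S(Y))+\log\det M$. The first two terms are integrable, so
\begin{equation}\label{eq:logdet}
\I(\theta)=-\EE\log\det M .
\end{equation}
Second, Gaussian integration by parts gives
\begin{equation}\label{eq:stein}
\EE[S(Y)\xi^\top]=\EE M=\Id-J(\theta).
\end{equation}
Third, almost everywhere the least eigenvalue of $DS$ is at least $\det DS=p/(\gamma\circ S)$, which is a positive continuous function. By mollification, $S$ is therefore \emph{strictly monotone}: $\<S(x)-S(y),x-y\>>0$ for all $x\neq y$.

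\subsection{Proof of Theorem~\ref{th:main}}\label{app:main}

We keep the notations $Y,p,S,M$, and write $\I:=\I(\theta)$, $\delta:=\delta(\theta)$ and $\beta:=\tr J(\theta)=\EE\tr(\Id-M)$.

\medskip\noindent\textbf{Proof of (a).}
The map $f_\theta=\Id-S$ is a Lipschitz gradient whose Jacobian lies between $0$ and $\Id$ almost everywhere. It is thus $1$-Lipschitz with a convex potential, and Proposition~\ref{prop:moreau} applies. We have $f_\theta(Y)-\theta=\xi-S(Y)$, and both $\xi$ and $S(Y)$ are standard Gaussian. By \eqref{eq:stein}, the risk is $2n-2\,\EE\tr M=2\beta$.

\medskip\noindent\textbf{Proof of (b).}
Let $p_2$ be the density of $Y+\theta'=\theta+\theta'+\xi$, and let $S_2:=S_{\theta+\theta'}$. Set
\[
Z:=S(Y),\qquad Z_2:=S_2(Y+\theta'),\qquad M_2:=DS_2(Y+\theta').
\]
The same noise $\xi$ appears in $Z$ and in $Z_2$. We first show that
\begin{equation}\label{eq:close}
\EE\|Z_2-Z\|^2\leq2\delta .
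\end{equation}
The argument is an interpolation of the kind used in transport proofs of Gaussian inequalities \cite{McCann97,Cordero}. Fix $t\in(0,1)$. For each value of $\theta'$, the map $y\mapsto(1-t)S(y)+tS_2(y+\theta')$ is Lipschitz and strictly monotone, hence injective. As $Y$ is independent of $\theta'$, Fact~\ref{fact:area} applied conditionally on $\theta'$ gives
\[
\EE\Big[\log\gamma\big((1-t)Z+tZ_2\big)+\log\det\big((1-t)M+tM_2\big)-\log p(Y)\Big]\leq0 .
\]
The function $\log\det$ is concave, and
\[
\log\gamma\big((1-t)Z+tZ_2\big)=(1-t)\log\gamma(Z)+t\log\gamma(Z_2)+\tfrac12t(1-t)\|Z_2-Z\|^2 .
\]
Using $p(Y)=\gamma(Z)\det M$ and $p_2(Y+\theta')=\gamma(Z_2)\det M_2$, we obtain
\[
\tfrac12t(1-t)\,\EE\|Z_2-Z\|^2\leq t\,\EE\big[\log p(Y)-\log p_2(Y+\theta')\big]=t\delta .
\]
Dividing by $t$ and letting $t\to0$ proves \eqref{eq:close}.

Next, define $b(\theta):=\EE[Z\,|\,\theta]$ and $c(\theta):=\EE[Z_2\,|\,\theta]$. Both are centered. Since $Z_2$ is symmetric in $\theta$ and $\theta'$, while $Z$ is centered and independent of $\theta'$,
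\[
\EE[Z_2-Z\,|\,\theta]=c(\theta)-b(\theta),\qquad\EE[Z_2-Z\,|\,\theta']=c(\theta').
\]
Centered functions of $\theta$ and centered functions of $\theta'$ form orthogonal subspaces of $L^2$. Bessel's inequality and \eqref{eq:close} give
\begin{equation}\label{eq:bias}
2\delta\geq\EE\|c(\theta)-b(\theta)\|^2+\EE\|c(\theta)\|^2\geq\tfrac12\EE\|b(\theta)\|^2 .
\end{equation}

Finally, apply the Gaussian Poincar\'e inequality to $\xi\mapsto S(\theta+\xi)$, conditionally on $\theta$. Since $0\preceq M\preceq\Id$,
\[
n-\EE\|b(\theta)\|^2=\EE\|Z-b(\theta)\|^2\leq\EE\tr(M^2)\leq\EE\tr M=n-\beta .
\]
Together with \eqref{eq:bias}, this gives $\beta\leq\EE\|b(\theta)\|^2\leq4\delta$.

\medskip\noindent\textbf{Proof of (c).}
Let $Y'$ be an independent copy of $Y$, with its own noise, and let $M':=DS(Y')$. We first show that
\begin{equation}\label{eq:rioul}
\I+\EE\log\det\frac{M+M'}2\leq\delta .
\end{equation}
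This is a form of Rioul's proof of the entropy power inequality \cite{Rioul}. Consider the Lipschitz map
\[
\Psi(y,y'):=\frac1{\sqrt2}\big(y+y',\ S(y)-S(y')\big).
\]
It is injective. Indeed, suppose $\Psi(x,x')=\Psi(y,y')$ and $u:=x-y=y'-x'\neq0$. Strict monotonicity gives $\<S(x)-S(y),u\>>0>\<S(x')-S(y'),u\>$, which contradicts $S(x)-S(y)=S(x')-S(y')$.

We have $|\det D\Psi(Y,Y')|=\det\frac{M+M'}2$. The first component of $\Psi(Y,Y')$ has the law of $(\theta+\theta')/\sqrt2+\xi$, and the second is standard Gaussian. Apply Fact~\ref{fact:area} with $q$ the product of these two densities. This gives
\[
2h(Y)+\EE\log\det\frac{M+M'}2\leq h\Big(\frac{\theta+\theta'}{\sqrt2}+\xi\Big)+h(\xi).
\]
Subtract $2h(\xi)$. By Lemma~\ref{lem:info}(a), the right-hand side becomes at most $\I(\theta+\theta')=\I+\delta$. This proves \eqref{eq:rioul}.

We now bound the determinant from below. We claim that
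\begin{equation}\label{eq:matrix}
\log\det(M+M')\geq\log\det M+\tr\big(M'\log(\Id+M^{-1})\big).
\end{equation}
Let $N:=(M')^{1/2}$, let $(v_j)$ be an orthonormal eigenbasis of $NM^{-1}N$, and set $u_j:=Nv_j$. Then
\[
\log\det(M+M')-\log\det M=\log\det(\Id+NM^{-1}N)=\sum_j\log\big(1+\<u_j,M^{-1}u_j\>\big).
\]
The spectral measure of $M^{-1}$ at $u_j$ has mass $\|u_j\|^2\leq1$, and $x\mapsto\log(1+x)$ is concave and vanishes at $0$. By Jensen's inequality, the $j$-th term is at least $\<u_j,\log(\Id+M^{-1})u_j\>$. Summing over $j$ proves \eqref{eq:matrix}.

Set $\Lambda:=\log\frac{\Id+M^{-1}}2$. It satisfies $0\preceq\Lambda\preceq-\log M$, so it is integrable. Inequality \eqref{eq:matrix} reads
\[
\log\det\frac{M+M'}2\geq\log\det M+\tr(M'\Lambda)-\log2\cdot\tr(\Id-M').
\]
By assumption $\EE M'\succeq\frac12\Id$, and $M'$ is independent of $\Lambda$. Hence $\EE\tr(M'\Lambda)\geq\frac12\EE\tr\Lambda$. By concavity, $\log\frac{1+m}2\geq-(1-m)\log2$ for $m\in[0,1]$. Therefore
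\[
\tr\Lambda\geq-\log\det M-\log2\cdot\tr(\Id-M).
\]
Taking expectations and using \eqref{eq:logdet}, we get
\[
\EE\log\det\frac{M+M'}2\geq-\I+\tfrac12(\I-\beta\log2)-\beta\log2 .
\]
With \eqref{eq:rioul}, this gives $\frac12\I-\frac32\beta\log2\leq\delta$, which is (c).

\medskip\noindent\textbf{Proof of (d).}
We choose a position for the prior, in the spirit of the radial isotropic position of \cite{Barthe,Forster}. Let $\A$ be the compact convex set of symmetric matrices $A$ with $0\preceq A\preceq\Id$.

\emph{The map $A\mapsto J(A\theta)$ is continuous on $\A$.} Let $A_j\to A$ and $S_j:=S_{A_j\theta}$. These maps are $1$-Lipschitz and $\EE S_j(A_j\theta+\xi)=0$, so the sequence $S_j(0)$ is bounded. By the Arzel\`a--Ascoli theorem, every subsequence has a further subsequence that converges locally uniformly. Its limit is the gradient of a convex function and sends the law of $A\theta+\xi$ to that of $\xi$. By uniqueness in Fact~\ref{fact:brenier}, the limit is $S_{A\theta}$. Continuity follows from \eqref{eq:stein} and dominated convergence.

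\emph{If $Av=0$, then $J(A\theta)v=0$.} We may assume $v\neq0$. The prior $A\theta$ takes its values in $v^\perp$. So the law of $A\theta+\xi$ is the product of a law on $v^\perp$ and of the standard Gaussian law on $\RR v$. By uniqueness, $S_{A\theta}$ is the product of a Brenier map on $v^\perp$ and of the identity on $\RR v$. Thus $f_{A\theta}$ is constant along $v$.

\emph{Conclusion.} Set $G(A):=\frac12\Id-J(A\theta)$, and let $\Pi$ be the projection onto $\A$ for the Frobenius norm. By Brouwer's theorem, the continuous map $A\mapsto\Pi(A+G(A))$ has a fixed point $A\in\A$. Write $G:=G(A)$. The fixed point equation means that $A$ maximizes $B\mapsto\tr(GB)$ over $\A$. Computing this trace in an eigenbasis of $G$ shows two things:
\begin{itemize}
\item $Av=v$ for each eigenvector $v$ of $G$ with a positive eigenvalue;
\item $Av=0$ for each eigenvector $v$ of $G$ with a negative eigenvalue.
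\end{itemize}
The second case cannot occur, since $Av=0$ implies $Gv=\frac12v$. Hence $G\succeq0$, and $A$ is the identity on $(\ker G)^\perp$. Take $F:=\ker G$. \qed

\subsection{Proofs of Lemmas~\ref{lem:info} and~\ref{lem:cover}}\label{app:lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:info}]
(a) For independent priors, $\I(\theta+\eta)-\I(\theta)=I(\eta;\theta+\eta+\xi)\geq0$. Let $\xi'$ be another independent standard Gaussian vector. Jointly with $\eta$, the vector $A\theta+A\eta+\xi$ has the law of $A(\theta+\eta+\xi)+(\Id-AA^\top)^{1/2}\xi'$. The claim follows by data processing.

(b) By the I-MMSE formula \cite{GSV},
\[
\I(\sqrt s\,\theta)=\frac12\int_0^s m(u)\,du,\qquad m(u):=\EE\big\|\theta-\EE[\theta\,|\,\sqrt u\,\theta+\xi]\big\|^2,
\]
and $m$ is nonincreasing. This gives the first claim, as well as $\mmse(\theta)\leq2\,\I(\theta)$ and $\I(\sqrt2\,\theta)\leq2\,\I(\theta)$. Estimating the component of $\theta$ in $F$ by that of the observation gives $\mmse(\theta)\leq\dim F+\mmse(Q_F\theta)$, and the second claim follows.

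(c) Write $\xi=\xi_1+\xi_2$ with independent Gaussian terms of covariance $\frac12\Id$. By data processing and subadditivity of entropy,
\[
\I(\theta+\eta)\leq I\big((\theta,\eta);(\theta+\xi_1,\eta+\xi_2)\big)\leq\I(\sqrt2\,\theta)+\I(\sqrt2\,\eta).
\]

(d) The argument is close to \cite{PW}. By Gibbs' inequality and \eqref{eq:tweedie},
\[
h(Y+\eta)\leq\EE V(Y+\eta)\leq h(Y)+\EE\<\eta,\nabla V(Y)\>+\eps^2/2 .
\]
As $\xi$ is centered and independent of $\eta$, the middle term equals $\EE\<\eta,\theta-\EE[\theta\,|\,Y]\>$. It is at most $\eps\sqrt{\mmse(\theta)}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
We use a Hellinger bound as in \cite{HO}. Let $\rho^2:=8(c+\log5)$ and $N:=\lfloor4e^c\rfloor+1\leq5e^c$. If the claim fails, greedy selection gives $x_1,\dots,x_N\in\Gamma$ at mutual distances larger than $\rho$. Let $\theta$ be uniform on these points, and set $L_j:=\gamma(\theta+\xi-x_j)/\gamma(\xi)$. Then $\EE[L_j^{1/2}\,|\,\theta]=e^{-\|\theta-x_j\|^2/8}$, so
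\begin{align*}
\I(\theta)=\log N-\EE\log\sum_jL_j&\geq\log N-2\log\EE\sum_jL_j^{1/2}\\
&\geq\log N-2\log\big(1+Ne^{-\rho^2/8}\big)\geq\log(N/4)>c .
\end{align*}
This contradicts $\capa(\Gamma)\leq c$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:sets}(b)}\label{app:sumset}

We adapt the classical passage from small sumsets to approximate groups, through popular differences and Ruzsa's covering argument; see \cite{Tao08}. A set is \emph{$r$-separated} if its mutual distances are larger than $r$. To each $u\in\X+\X$, assign the center $z(u)$ of one of the given balls that contains it.

\medskip\noindent\textbf{Differences.}
Let $W$ be a maximal $4\eps$-separated subset of $\X-\X$, and write each $w\in W$ as $a_w-b_w$ with $a_w,b_w\in\X$. The map
\[
(w,x)\in W\times\X\ \longmapsto\ \big(z(a_w+x),\,z(b_w+x)\big)
\]
is injective. Indeed, the difference of the two centers is within $2\eps$ of $w$, which determines $w$, and then the first center determines $x$. Hence $|W|\leq K^2|\X|$. For each $d\in\X-\X$, choose $w(d)\in W$ within $4\eps$ of $d$.

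\medskip\noindent\textbf{Popular differences.}
Let $D$ be the set of $d\in\X-\X$ such that at least $|\X|/(2K^2)$ pairs $(a,b)\in\X^2$ satisfy $\|a-b-d\|\leq8\eps$. Then $D=-D$ and $0\in D$.

If $a-b\notin D$, the fiber of the map $(a,b)\mapsto w(a-b)$ through $(a,b)$ has fewer than $|\X|/(2K^2)$ elements. So there are at most $|\X|^2/2$ such pairs. Consequently, for some $b_0\in\X$, the set $\X_0:=(\X-b_0)\cap D$ has at least $|\X|/2$ elements.

\medskip\noindent\textbf{Fivefold sums.}
Let $E$ be a $120\eps$-separated subset of $D+D+D+D+D$. For each $y\in E$, fix a decomposition $y=d_1+\dots+d_5$ with $d_i\in D$. There are at least $(|\X|/(2K^2))^5$ choices of pairs $(a_i,b_i)\in\X^2$ with $\|a_i-b_i-d_i\|\leq8\eps$ for $1\leq i\leq5$. For each choice, record $b_1$ and the five elements $w_i:=w(a_i-b_{i+1})$, where $b_6:=b_1$.

The sum $w_1+\dots+w_5$ is within $60\eps$ of $y$, so the record determines $y$, and hence the $d_i$. Since $\X$ is $120\eps$-separated, $b_i$ and $d_i$ determine $a_i$, while $a_i$ and $w_i$ determine $b_{i+1}$. The record therefore determines the whole choice. It follows that
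\[
|E|\Big(\frac{|\X|}{2K^2}\Big)^5\leq|\X|\,|W|^5,\qquad\text{so}\qquad|E|\leq32K^{20}|\X| .
\]

\medskip\noindent\textbf{Conclusion.}
Let $\Theta:=D+D$, which contains $\X_0$. Let $T$ be a maximal subset of $\Theta+\Theta$ such that the sets $t+\X_0$, for $t\in T$, are at mutual distances larger than $120\eps$. Then $T+\X_0$ is a $120\eps$-separated subset of $D+D+D+D+D$ with $|T||\X_0|$ elements. Hence $|T|\leq64K^{20}$. By maximality,
\[
\Theta+\Theta\subset T+\X_0-\X_0+120\eps\B\subset\Theta+T+120\eps\B .
\]
Apply part (a) to $\Theta$, with $64K^{20}$ and $120\eps$ in place of $K$ and $\eps$. For a universal $C$, the set $\X_0$ is covered by $K^C$ translates of $F+C\eps\B$, where $\dim F\leq C\log K$. One of them contains at least $K^{-C}|\X|/2$ points of $\X_0$. Translating back by $b_0$ and increasing $C$ completes the proof. \qed

\end{document}
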